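\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Derivation of mass-action reaction-diffusion systems]{Rigorous derivation of mass-action reaction-diffusion systems from Brownian particles with reactions of arbitrary order}
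\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the reaction-diffusion system of an arbitrary finite chemical reaction network from Smoluchowski's particle model, in which Brownian particles react as soon as they reach a microscopic reaction zone. Reactions may be of any order, reversible or autocatalytic, and the limiting rate constants are given by the capacities of the zones. The result holds in dimension $d\geq3$, with a rate, for as long as the limiting solution is bounded. Each order of reaction receives its own length scale, which keeps all orders visible and prevents them from interfering. Products are released with a random displacement whose scale exceeds that of the largest zone by at least a power of $\log N$. In general this scale cannot be much smaller than the zone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The law of mass action says that a chemical reaction proceeds at a rate proportional to the product of the concentrations of its reactants. For substances which also diffuse, it leads to the system
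\begin{equation}\label{RD}
\partial_tu_a=D_a\Delta u_a+F_a(u),\qquad
F_a(u)=\sum_{y\in\cY}\kappa_y\,u^y\sum_{y'}p(y,y')(y'_a-y_a).
\end{equation}
Here $a$ ranges over a finite set $\mathcal S$ of species, with diffusivities $D_a>0$. A \emph{complex} is a vector $y\in\mathbb N_0^{\mathcal S}$, its \emph{order} is $|y|=\sum_ay_a$, and $u^y=\prod_au_a^{y_a}$. Each complex in a finite set $\cY$ of nonzero complexes reacts with rate constant $\kappa_y$. It turns into $y'$ with probability $p(y,y')$, where $p(y,\cdot)$ has finite support.

Smoluchowski \cite{Sm} proposed a microscopic mechanism for this law. Molecules perform independent Brownian motions, and two of them react at the moment they come within distance $R$. In three dimensions he found the rate constant $4\pi(D_1+D_2)R$. This model underlies widely used simulation methods, see e.g.\ \cite{AB}. Flegg \cite{Fl} extended the computation, formally, to reactions among any number of molecules. Such reactions are present in the standard models of bistability and pattern formation: the Schl\"ogl model, the Brusselator and the Gray--Scott model all contain a trimolecular step.

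Rigorous derivations of \eqref{RD} fall into two groups. In the first, reactions are slow on the scale at which particles interact, so the particles are well mixed there and the rate constant is an input. This is the case for lattice models \cite{AT,DFL}, moderate interactions \cite{Oe} and mean-field interactions \cite{LLN,IMS}. The second group concerns the \textbf{diffusion-limited} regime of Smoluchowski, the analogue of the Boltzmann--Grad limit. There a close encounter ends in a reaction with probability of order one, strong short-range correlations form, and the rate constant has to be identified. In this regime Lang and Nguyen \cite{LN} treated coagulating spheres, Sznitman \cite{Sz} annihilating spheres, and Hammond and Rezakhanlou \cite{HR} coagulation with mass-dependent diffusivities. All three works concern binary reactions which decrease the number of particles.

To our knowledge, no derivation in the diffusion-limited regime is available for a reaction of order three or more, nor for general networks of order two. In this paper we give one for every finite network.

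\subsection{Challenges of keeping all orders visible}
A group of $k$ Brownian particles has $d(k-1)$ relative coordinates. It meets a zone of size $\epsilon$ at a rate proportional to the capacity $\epsilon^{d(k-1)-2}$. Among $N$ particles, each one therefore reacts in groups of $k$ at a rate $N^{k-1}\epsilon^{d(k-1)-2}$. No single $\epsilon$ makes this of order one for two values of $k$.

Ampatzoglou and Pavlovi\'c \cite{AP} met the same obstruction for ballistic particles with binary and ternary collisions. They removed it by giving the two kinds of interaction separate ranges $\epsilon_2\ll\epsilon_3$, tied to $N$ by a common scaling. They then used the gap between the ranges to show that the two kinds decouple; see \cite{APW} for collisions of higher order. Their idea is our starting point. We give reactions of order $k$ the range $\epsilon_k$ defined by
\begin{equation}\label{scaling}
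N^{k-1}\epsilon_k^{\,d(k-1)-2}=1,\qquad k\geq2.
\end{equation}
Thus $\epsilon_2\ll\epsilon_3\ll\dots\ll N^{-1/d}$, and each ratio is a power of $N$. The exponents obtained for $d=3$, namely $\epsilon_2=N^{-1}$ and $\epsilon_3=N^{-1/2}$, also govern dilute Bose gases with two-body and three-body forces \cite{NRT,Vi}.

A second challenge comes from the products. If $C\to A+B$ leaves $A$ and $B$ inside the zone of $A+B\to C$, they recombine at once and \eqref{RD} is false. Simulations avoid this with an unbinding radius \cite{AB}. We release each product with a random displacement of size $\eta$, larger than the zones but no larger than the interparticle distance $N^{-1/d}$.

\subsection{Strategy of the derivation and statement of the main result}
We attach to each group of particles the equilibrium potential of its zone, cut off at a length $\ell$ slightly above $N^{-1/d}$. It\^o's formula for the sum of these potentials expresses the number of reactions through a smooth interaction of range $\ell$. That interaction involves many particles, so a local law of large numbers applies to it. Correctors of this type were used for pairs in \cite{HR}, and interactions of intermediate range go back to \cite{Oe}.

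Informally, the result is as follows. The precise version is Theorem \ref{main}.

\smallskip
\noindent\textbf{\textit{Statement of the main result}:} \textit{Let $d\geq3$, and let $K$ be the highest order in the network. Suppose that the zones scale as in \eqref{scaling} and that $(\log N)^{C}\epsilon_K\leq\eta\leq N^{-1/d}$, with $C$ large. Then the empirical densities on the torus converge to the solution of \eqref{RD} on every compact subinterval of its lifespan. For $|y|\geq2$, the constant $\kappa_y$ is the capacity of the zone of $y$ divided by $\prod_ay_a!$.}
\smallskip

There is no smallness assumption, and the network need not conserve mass or dissipate an entropy. We do not treat $d\leq2$, infinitely many species, or products released at contact. In particular, our theorem does not contain the coagulation results of \cite{LN,HR}.

\subsection{Difficulties faced in the proof}
There are two main difficulties.
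\begin{enumerate}[(I)]
\item \textbf{Creation of particles.} In a general network the system is not dominated by independent Brownian motions, and one must rule out local avalanches of reactions. We restart the process over short time windows, in the spirit of \cite{DP}, and reveal the particles in their order of creation. Each new path is independent of the entire free continuation of the older ones. It follows that a small space-time box contains only logarithmically many reactions (Proposition \ref{local}).
\item \textbf{Overlapping reactions.} A reaction can remove a particle which was about to take part in another reaction, possibly of a different order. This is the counterpart of the simultaneous binary and ternary interactions of \cite{AP}. Because $\epsilon_{k-1}\ll\epsilon_k$, it forces some group of particles into a set of negligible capacity (Section \ref{sec:geo}).
\end{enumerate}

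\subsection{Notation}
\begin{itemize}
\item $\T^d=\R^d/\mathbb Z^d$ with $d\geq3$, and $P^a_t=e^{tD_a\Delta}$ has kernel $p^a_t$.
\item $y!=\prod_ay_a!$, $K=\max\{2,\max_{y\in\cY}|y|\}$ and $d_n=d(n-1)$.
\item $x\lesssim y$ and $x=O(y)$ allow constants depending on the fixed data, but not on $N$. We write $x\approx y$ if $x\lesssim y\lesssim x$. Throughout, $N$ is large.
\item An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-M})$ for every $M$. Our bounds are uniform, so polynomially many such events can be intersected.
\end{itemize}

\section{Reaction zones}
\subsection{Relative coordinates}
Let $\ba=(a_1,\dots,a_n)$, $n\geq2$, be a list of species. For points $x_1,\dots,x_n$ in a small ball, set
\[
z=(x_2-x_1,\dots,x_n-x_1)\in\R^{d_n},\qquad
\bar x=\bar D\sum_{i=1}^n\frac{x_i}{D_{a_i}},\qquad
\bar D=\Big(\sum_{i=1}^n\frac1{D_{a_i}}\Big)^{-1}.
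\]
The change of variables to $(\bar x,z)$ has Jacobian one. On functions of $z$, the operator $\cL=\sum_iD_{a_i}\Delta_{x_i}$ is elliptic with constant coefficients. Since $\sum_i\nabla_{x_i}g(z)=0$, we have
\begin{equation}\label{split}
\sum_iD_{a_i}\Delta_{x_i}\big[g(z)\phi(\bar x)\big]=\phi\,\cL g+\bar D\,g\,\Delta\phi.
\end{equation}
The fundamental solution $\Gamma$ of $-\cL$ satisfies $\Gamma\approx|z|^{2-d_n}$ and $|\nabla^j\Gamma|\lesssim|z|^{2-d_n-j}$. Note that $d_n\geq3$.

\subsection{Capacities and rate constants}
For each $y\in\cY$ of order $k\geq2$, fix a list $\ba$ which contains each species $a$ exactly $y_a$ times.

\begin{definition}
A reaction zone for $y$ is a nonempty compact set $\cZ_y\subset\R^{d_k}$ with two properties. It is invariant under permutations of particles of the same species, and each of its points is the vertex of a truncated open cone contained in it. We set
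\begin{equation}\label{rate}
\capa(\cZ_y)=\inf\Big\{\int\sum_iD_{a_i}|\nabla_{x_i}g|^2\,dz:\ g\in C_c^\infty,\ g\geq1\text{ on }\cZ_y\Big\},\qquad
\kappa_y=\frac{\capa(\cZ_y)}{y!}.
\end{equation}
For $y\in\cY$ of order one, $\kappa_y>0$ is a given number.
\end{definition}

A linear change of variables turns $\cL$ into the Laplacian, so the following facts are classical \cite{PS}. There is a positive measure $\sigma$ on $\epsilon_k\cZ_y$ whose potential $\omega=\Gamma*\sigma$ is continuous, takes values in $[0,1]$, and equals $1$ on $\epsilon_k\cZ_y$. Outside this set $\omega$ is smooth and $\cL\omega=0$. By \eqref{scaling}, the mass of $\sigma$ is
\begin{equation}\label{mass}
\capa(\epsilon_k\cZ_y)=N^{1-k}\capa(\cZ_y).
\end{equation}
We call $\omega$ the \emph{reaction potential} of $y$.

\begin{remark}\label{ball}
For the zone $\{\sum_i|x_i-\bar x|^2/D_{a_i}\leq R^2\}$, which is of the type proposed in \cite{Fl},
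\[
\capa(\cZ_y)=(d_k-2)\,|\mathbb S^{d_k-1}|\,R^{d_k-2}\Big(\bar D^{-1}\prod_iD_{a_i}\Big)^{d/2}.
\]
For $k=2$ and $d=3$, this is $4\pi(D_{a_1}+D_{a_2})$ times the reaction distance, as found by Smoluchowski.
\end{remark}

\section{Dynamics of the particles}
Let $u_a(0)\geq0$ be Lipschitz functions on $\T^d$. Let $\nu$ be a probability measure on the unit ball of $\R^d$ such that
\begin{equation}\label{nu}
\nu(B(x,r))\lesssim r\qquad\text{for all }x\in\R^d,\ r>0.
\end{equation}
The uniform measures on the ball and on the sphere are examples.

Initially there are $\lfloor N\int u_a(0)\rfloor$ particles of species $a$, placed independently with density proportional to $u_a(0)$. Particles are labelled in their order of creation, with the initial ones first. Each label $i$ carries a standard Brownian motion $B_i$, a vector $\zeta_i$ of law $\nu$, and Poisson clocks. The $m$-th reaction carries a uniform variable which selects its outcome. All these objects are independent. The evolution is as follows.
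\begin{enumerate}[(I)]
\item A particle $i$ of species $a$ moves by $dx_i=\sqrt{2D_a}\,dB_i$.
\item If the species of a particle is a complex $y\in\cY$ of order one, the particle reacts when its clock of rate $\kappa_y$ rings. The \emph{site} of the reaction is its position.
\item A set of $k\geq2$ particles forming a complex $y\in\cY$ reacts as soon as $z\in\epsilon_k\cZ_y$. The site is $\bar x$.
\item In a reaction the reactants are removed and $y'$ is drawn from $p(y,\cdot)$. The particles of $y'$ are then created one after another, particle $i$ at the site plus $\eta\zeta_i$.
\end{enumerate}
If several sets can react at the same time, we process the first in the lexicographic order of labels, and repeat until no zone is occupied. This rule also applies at time $0$. The process is thus defined until it \emph{explodes}, that is, until infinitely many reactions have occurred. We write
\[
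\mu^a_t=\frac1N\sum_{i\text{ present, of species }a}\delta_{x_i(t)}
\]
for the state after all reactions at time $t$, and $\mu^a_{0-}$ for the initial state. The \emph{extended path} of a particle is its motion (I), continued after its removal.

\begin{remark}\label{order}
Let $\cG_i$ be generated by all the outcome variables and by all the variables attached to the labels $\leq i$. The evolution up to the creation of particle $i$ involves only smaller labels. Hence the time and site of this creation, the species of $i$, and the whole extended paths of the older particles are $\cG_{i-1}$-measurable. The variables attached to $i$ are independent of $\cG_{i-1}$.
\end{remark}

\section{Convergence statement}
Let $u$ be the maximal mild solution of \eqref{RD}, with the constants \eqref{rate} and initial datum $u(0)$. It is defined on an interval $[0,T_*)$, and either $T_*=\infty$ or $\|u(t)\|_\infty\to\infty$ as $t\to T_*$. By Duhamel's formula, on compact subintervals $u$ is Lipschitz in $x$ and $\frac12$-H\"older in $t$.

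\begin{theorem}[Convergence]\label{main}
There is $A=A(d,K)$ with the following property. Let $T<T_*$, and let $G=G_N$ and $\eta=\eta_N$ satisfy
\begin{equation}\label{hyp}
G\geq(\log N)^4,\qquad G^A\epsilon_K\leq\eta\leq N^{-1/d}.
\end{equation}
Partition $\T^d$ into cubes of side $\ell_0=1/\lfloor N^{1/d}/G\rfloor$. Then, with overwhelming probability, the process does not explode in $[0,T]$, and the following hold.
\begin{enumerate}[(i)]
\item For all $t\in[0,T]$, all species $a$ and all cubes $q$ of the partition,
\[
\Big|\mu^a_t(q)-\int_qu_a(t,x)\,dx\Big|\lesssim\frac{|q|}{G}.
\]
\item For $y\in\cY$ and a given $\psi\in C^2_c([0,T)\times\T^d)$,
\[
\Big|\frac1N\sum_{\text{reactions of }y}\psi(\text{time},\text{site})-\kappa_y\int_0^T\!\!\int_{\T^d}\psi\,u^y\,dx\,dt\Big|\lesssim\frac1G.
\]
\end{enumerate}
\end{theorem}

In particular $\mu^a_t\to u_a(t)\,dx$ weakly, uniformly on $[0,T]$. The rate is a power of $N$ whenever $\eta/\epsilon_K$ is. The choice $G=(\log N)^4$ gives a law of large numbers in cubes with polylogarithmically many particles.

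\begin{remark}
The lower bound on $\eta$ is sharp up to the logarithmic factor. Consider $A+B\rightleftharpoons C$ with zone $\{|x_1-x_2|\leq1\}$, started with particles of species $C$ only. If $\eta\leq\epsilon_2/2$, every dissociation is undone at the same instant. Then $\mu^A_t=0$ for all $t$, whereas $u_A(t)>0$ for $t>0$.
\end{remark}

Combining the theorem with the construction of H\'ars and T\'oth \cite{HT}, we obtain the following.

\begin{corollary}
Let $(F_a)$ be polynomials such that every monomial of $F_a$ with a negative coefficient is divisible by $u_a$. Then $\partial_tu_a=D_a\Delta u_a+F_a(u)$ is the limit, in the sense of Theorem \ref{main}, of a particle system as above.
\end{corollary}
\begin{proof}
Add a species of constant concentration $1$ and multiply the constant terms by it. We can then write $F_a=\sum_{y\neq0}c_{a,y}u^y$. For each $y$ that occurs, set $\kappa_y=\sum_a|c_{a,y}|$. With probability $|c_{a,y}|/\kappa_y$, let $y$ gain or lose one particle of species $a$, according to the sign of $c_{a,y}$. For $|y|\geq2$, choose $R$ in Remark \ref{ball} so that \eqref{rate} holds.
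\end{proof}

\section{Local estimates}
\subsection{Choice of parameters}
Put $L=(\log N)^2$, so that $G\geq L^2$, and
\begin{gather*}
\ell=G^2N^{-1/d},\qquad\lambda=1/\lfloor N^{1/d}G^{-10K}\rfloor,\qquad h=\lambda^2,\\
\Lambda=N\ell^d=G^{2d},\qquad\Xi=\Lambda^K,\qquad\Theta=\Xi^{100},\qquad r_k=\Theta\epsilon_k,\qquad r_*=\Theta r_K.
\end{gather*}
Then $N\ell_0^d\approx G^d$ and $N\lambda^d\approx\Xi^5$. By \eqref{hyp} we have $G^A\leq\eta/\epsilon_K\leq N$. We may therefore fix $A=A(d,K)$ so large that
\begin{equation}\label{par}
r_*\leq\frac\eta\Theta,\qquad\lambda\leq\frac1\Theta,\qquad
\frac{\epsilon_{n-1}}{\epsilon_n}\leq\Theta^{-dK-1}\quad(3\leq n\leq K+1).
\end{equation}
The lengths are ordered as
\[
\epsilon_K\ll r_K\ll r_*\ll\eta\leq N^{-1/d}\ll\ell_0\ll\ell\ll\lambda.
\]
Densities are measured at scale $\ell_0$, potentials are cut off at scale $\ell$, and test functions vary at scale $\lambda$. A particle is \emph{crowded} if another present particle lies within distance $r_*$ of it.

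\subsection{The halted process}
Partition $\T^d$ into \emph{cells} of side $\lambda$. Fix $T'\in(T,T_*)$, and let $t_j=jh$ and $J=\lceil T'/h\rceil$. The \emph{windows} are $I_0=[0,t_1]$ and $I_j=(t_j,t_{j+1}]$ for $j\geq1$. We measure the error by
\begin{equation}\label{ej}
e_j=\max_a\|P^a_h\mu^a_{t_j}-u_a(t_j)\|_\infty\quad(j\geq1),\qquad e_0=e_{-1}=0.
\end{equation}

\begin{definition}\label{halt}
We halt the process at the first of the following moments, and call its time $\tau$:
\begin{enumerate}[(a)]
\item right after a reaction which brings the number of reactions in one cell and one window above $L$;
\item at a time $t_j$ with $e_j>1$;
\item at time $t_J$.
\end{enumerate}
\end{definition}
The halted process does not explode, and it uses at most $N^3$ labels.

\subsection{Structure of the configurations}
The configurations visited by the process are understood to include the initial one, and the intermediate ones during a reaction.

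\begin{proposition}\label{local}
W.o.p.\ the following hold for every $j<J$ such that $j=0$ or $t_j<\tau$, and every configuration visited by the halted process at a time $t\in I_j$.
\begin{enumerate}[(i)]
\item $|\mu^a_t(q)-\int_qu_a(t)|\lesssim(e_{j-1}+G^{-1})|q|$ for all species $a$ and all cubes $q$ of side $\ell_0$ in the partition.
\item Every cell contains $O(L\Lambda)$ crowded particles.
\item At most $L$ reactions during $I_j$ have their site in any given cell.
\end{enumerate}
In particular, w.o.p.\ the process is not halted by rule (a).
\end{proposition}
\begin{proof}
By Gaussian tail bounds, w.o.p.\ all extended paths satisfy
\begin{equation}\label{mod}
|x_i(t)-x_i(s)|\leq L\max\{|t-s|,N^{-10}\}^{1/2},\qquad s,t\leq T'+1.
\end{equation}
Fix $j$. If $j\geq2$, we condition on the process up to time $t_{j-1}$, on the event $\tau>t_{j-1}$, and restart it with fresh variables. We call the particles present at $t_{j-1}$ \emph{old}. If $j\leq1$, the old particles are the initial ones. The particles created afterwards, up to time $\min\{\tau,t_{j+1}\}$, are \emph{new}.

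The extended paths of the old particles are independent. For $t\in[t_j,t_{j+2}]$, let $Nv_a(t)$ be the sum of their densities for species $a$. If $j\geq2$, then $v_a(t)=P^a_{t-t_j}P^a_h\mu^a_{t_{j-1}}$. If $j\leq1$, then $v_a(t)=P^a_tu_a(0)+O(1/N)$. In both cases
\begin{equation}\label{v}
\|v_a(t)-u_a(t)\|_\infty\leq e_{j-1}+O(\lambda),\qquad\text{and hence}\qquad\|v_a(t)\|_\infty\lesssim1.
\end{equation}

\emph{Step 1: Proof of (i).} Apply Lemma \ref{mart}(i), with $\theta=G^{-d/2}$, to the number of old extended paths in a cube. We do so at all times in $N^{-10}\mathbb Z$, for the cubes $q$ enlarged and shrunk by $LN^{-5}$. With \eqref{mod}, we find that w.o.p.\ the number of old extended paths of species $a$ in $q$ is
\[
N\int_qv_a(t)+O(LG^{d/2}),\qquad\text{for all }t\in[t_j,t_{j+2}].
\]
The number of present particles differs from this only through reactions in $I_{j-1}\cup I_j$. By \eqref{mod}, only sites within distance $O(L\lambda)$ of $q$ matter. By rule (a), there are $O(L^{d+1})$ such reactions. Since $LG^{d/2}+L^{d+1}\lesssim G^{d-1}$, part (i) follows from \eqref{v}.

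The same argument shows that, w.o.p., at most $n_*=O(\Xi^5)$ extended paths, old or new, lie within distance $\lambda$ of any cell at any time in $[t_j,t_{j+2}]$.

\emph{Step 2: Close approaches are rare.} Fix a cell $Q$, and let $\mathcal T=r_*^2\mathbb Z\cap[t_j,t_{j+1}+r_*^2]$. For an old or new particle $i$, let $E_i$ be the event that one of the following occurs:
\begin{itemize}
\item at some $t\in\mathcal T$ not before its creation, $x_i(t)$ is within $3Lr_*$ of a point $x_{i'}(t)$, where $i'<i$ and $x_{i'}(t)$ is within $\lambda$ of $Q$;
\item its clock rings at some $t\in I_j$ after its creation, with $x_i(t)\in Q$.
\end{itemize}
All positions here refer to extended paths. Call $i$ \emph{regular} if two conditions hold. First, at each $t\in\mathcal T$ at most $n_*$ paths with smaller label are within $\lambda$ of $Q$. Second, $i$ is either old, or is created at a site within $CL\lambda$ of $Q$, for a large constant $C$. By Remark \ref{order}, regularity is $\cG_{i-1}$-measurable, and $E_i$ is $\cG_i$-measurable.

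We sum $\mathbb P(E_i\mid\cG_{i-1})$ over the regular particles. At each $t\in\mathcal T$, the set which an old particle $i$ has to hit increases with $i$. For regular $i$, it is a union of at most $n_*$ balls of radius $3Lr_*$. By \eqref{v}, the old particles therefore contribute at most a constant times
\[
\frac h{r_*^2}\,Nn_*(Lr_*)^d+N\lambda^dh
\lesssim L^d\,\Xi^{10}\Big(\frac{r_*}\lambda\Big)^{d-2}+\Xi^5h
\lesssim L^d\,\Xi^{10}\Theta^{-1}.
\]

By rule (a), there are $O(L^{d+1})$ regular new particles. Take one of them, and number the times of $\mathcal T$ from its creation onwards by $m=0,1,\dots$. At the $m$-th time its age is at least $mr_*^2$. The conditional probability that it then lies in a given ball of radius $3Lr_*$ is $O(Lr_*/\eta)$ by \eqref{nu}. It is also $O(L^dm^{-d/2})$, by the bound on the heat kernel. We use the first estimate for $m\leq\Theta^{2/3}$ and the second for larger $m$. Since $d\geq3$,
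\[
\mathbb P(E_i\mid\cG_{i-1})\lesssim n_*L^d\Theta^{-1/3}+h.
\]
As $L^{2d+1}\leq\Xi$ and $\Theta=\Xi^{100}$, the total over all regular particles is at most $1$. Lemma \ref{mart}(ii), with $\theta=1$ and $x=L/2$, shows that w.o.p.\ $E_i$ occurs for at most $L$ regular particles.

\emph{Step 3: Proof of (ii) and (iii).} Suppose that two present particles are within $r_*$ of each other, and within $\lambda/2$ of $Q$, at some time of $I_j$. By \eqref{mod}, at the next time of $\mathcal T$ their extended paths are within $3Lr_*$ of each other and within $\lambda$ of $Q$. So $E_i$ occurs for the younger one. By Step 1 and \eqref{mod}, this particle is regular.

The reactants of a reaction are within $O(\epsilon_K)\ll r_*$ of each other. Hence every reaction in $I_j$ with site in $Q$, including those of order one, removes a regular particle for which $E_i$ occurs. A particle is removed only once, and (iii) follows.

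Finally, every crowded particle in $Q$ is within $r_*$ of a present regular particle for which $E_i$ occurs, possibly itself. By (i), a ball of radius $r_*$ contains $O(\Lambda)$ particles. This gives (ii).
\end{proof}

\section{Geometric estimates}\label{sec:geo}
\subsection{Overlapping reactions}
A set of $k$ particles, $2\leq k\leq K$, is \emph{tight} if its diameter is at most $r_k$. The reactants of a reaction of order at least two form a tight set. We call such a reaction \emph{overlapping} if, just before it, a different tight set meets the set of reactants. For $3\leq n\leq K+1$, define
\[
\cB_n=\big\{z\in\R^{d_n}:\ \diam\{x_1,\dots,x_n\}\leq2r_{\min\{n,K\}},\ \ |x_1-x_2|\leq r_{n-1}\big\}.
\]

\begin{lemma}\label{comb}
Just before an overlapping reaction there are $n$ distinct particles, $3\leq n\leq K+1$, which include a reactant and whose relative coordinates, in some ordering, lie in $\cB_n$.
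\end{lemma}
\begin{proof}
Denote the two tight sets by $S$ and $S'$, with $k=|S|\leq|S'|=k'$. Whichever of them reacts, $S'$ contains a reactant.

If $S\subset S'$, then $k<k'$. List $S'$ starting with two elements of $S$. Since $r_k\leq r_{k'-1}$, we obtain a point of $\cB_{k'}$.

Otherwise, append to $S'$ one element of $S\setminus S'$. The resulting set has diameter at most $r_k+r_{k'}\leq2r_{k'}$. Its first two points are within $r_{k'}$, so we obtain a point of $\cB_{k'+1}$.
\end{proof}

The next lemma is where the separation of the ranges $\epsilon_k$ decouples the different orders.

\begin{lemma}\label{thin}
For every list of $n$ species, $3\leq n\leq K+1$, there is a smooth function $\sigma\geq0$, supported in $\{|z|\lesssim r_K\}$, such that $\omega=\Gamma*\sigma$ satisfies
\[
0\leq\omega\leq1,\qquad\omega\gtrsim1\ \text{ on }\cB_n,\qquad N^{n-1}\int\sigma\lesssim\Theta^{-1}.
\]
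\end{lemma}
\begin{proof}
Write $r=r_{n-1}$. Let $\sigma$ be $cr^{-2}$ times a smooth cutoff which equals $1$ on the $r$-neighborhood of $\cB_n$ and vanishes outside its $2r$-neighborhood. Around each point of $\cB_n$ we have $\sigma=cr^{-2}$ on a ball of radius $r$. Hence $\omega\gtrsim c$ on $\cB_n$.

The support of $\sigma$ lies in the tube $\{|x_2-x_1|\leq3r\}$. Integrating $\Gamma$ over the other $d_n-d$ coordinates gives
\[
\omega\lesssim cr^{-2}\sup_{\xi\in\R^d}\int_{|\xi'|\leq3r}|\xi-\xi'|^{2-d}\,d\xi'\lesssim c.
\]
We fix $c$ so that $\omega\leq1$. Finally, by \eqref{scaling} and \eqref{par},
\[
\int\sigma\lesssim r_{n-1}^{d-2}\,r_n^{d(n-2)}
=\Theta^{d_n-2}\Big(\frac{\epsilon_{n-1}}{\epsilon_n}\Big)^{d-2}N^{1-n}\leq\Theta^{-1}N^{1-n}.\qedhere
\]
\end{proof}
We call these functions $\omega$ the \emph{overlap potentials}.

\subsection{Truncation of the potentials}
From now on, a \emph{potential} is one of the finitely many reaction or overlap potentials $\omega=\Gamma*\sigma$, together with its list of $n$ species. Its \emph{strength} $\mathfrak m$ is $N^{n-1}$ times the mass of $\sigma$. By \eqref{mass} and Lemma \ref{thin},
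\begin{equation}\label{strength}
\mathfrak m=y!\,\kappa_y\ \text{ for the reaction potential of }y,\qquad
\mathfrak m\lesssim\Theta^{-1}\ \text{ for an overlap potential.}
\end{equation}
Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ for $|z|\leq1/2$ and to $0$ for $|z|\geq1$. Set $W=\chi(z/\ell)\omega$.

\begin{lemma}\label{trunc}
In the sense of distributions, $\cL W=U-\sigma$. The function $U$ is smooth, is supported in $\{\ell/2\leq|z|\leq\ell\}$, and satisfies
\begin{equation}\label{U}
N^{n-1}\int U=\mathfrak m,\qquad N^{n-1}\big(|U|+\ell|\nabla U|\big)\lesssim\mathfrak m\,\ell^{-d_n}.
\end{equation}
Moreover, $W\lesssim\Theta^{-1}$ if the diameter of the $n$ points exceeds $r_*$. For a reaction potential, the same holds as soon as the diameter exceeds $r_n$.
\end{lemma}
\begin{proof}
The measure $\sigma$ is supported in $\{|z|\lesssim r\}$, with $r=\epsilon_n$ for a reaction potential and $r=r_K$ for an overlap potential. In both cases $r\ll\ell$, so $U=\cL(\chi(\cdot/\ell)\omega)-\chi(\cdot/\ell)\cL\omega$ has the stated support. Its bounds follow from those on $\Gamma$. Since $W$ has compact support, $\int U$ equals the mass of $\sigma$.

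For $|z|\geq Cr$, the function $\omega$ is comparable to a multiple of $|z|^{2-d_n}$. As $\omega\leq1$, this gives $\omega\lesssim(r/|z|)^{d_n-2}\leq r/|z|$ there. The last two claims follow.
\end{proof}

\section{Counting the reactions}\label{sec:count}
\subsection{Weights}
Fix $t^*=t_{j^*}$ with $1\leq j^*\leq J$, and $x_0\in\T^d$. For $0\leq s\leq t^*$, put
\[
\varrho(s)=(t^*-s+h)^{1/2},\qquad
w(s,x)=\sum_{m\in\mathbb Z^d}\varrho^{-d}\Big(1+\frac{|x-x_0+m|^2}{\varrho^2}\Big)^{-d}.
\]
Then
\begin{equation}\label{w}
\int w\,dx\approx1,\qquad\frac wN\lesssim\Xi^{-5},\qquad
w(s,x)\approx w(s,x')\ \text{ if }|x-x'|\lesssim\lambda,\qquad\int_0^{t^*}\frac{ds}{\varrho^2}\lesssim L.
\end{equation}
A deterministic function $\phi(s,x)$ is \emph{admissible} if it is $C^1$ in $s$ and $C^2$ in $x$, and
\[
|\phi|+\varrho|\nabla\phi|+\varrho^2\big(|\partial_s\phi|+|\nabla^2\phi|\big)\lesssim w.
\]
The weight $w$ and the heat kernels $p^a_{t^*-s+h}(x_0-x)$ are admissible.

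In this section, time integrals and sums over reactions run over $[0,t^*]$, and martingales are stopped at $\min\{\tau,t^*\}$. Each estimate is asserted w.o.p.\ on the event $\{\tau\geq t^*\}$, uniformly in $t^*$, $x_0$ and $\phi$. We always apply Lemma \ref{mart} first, and then bound the brackets and compensators pathwise on the event of Proposition \ref{local}. Set
\[
\cR_y(\phi)=\frac1N\sum_{\text{reactions of }y}\phi(\text{time},\text{site}),\qquad\cR=\sum_{y\in\cY}\cR_y(w).
\]
By rule (a), $\cR$ is finite.

Given a potential, a \emph{tuple} $\alpha$ is an ordered list of $n$ distinct present particles of the prescribed species. Its coordinates are $(\bar x_\alpha,z_\alpha)$. In sums over $\alpha$, the functions $W$ and $U$ are evaluated at $z_\alpha$, and the functions $w$ and $\phi$ at $(s,\bar x_\alpha)$. By Proposition \ref{local}(i), a ball of radius $O(\ell)$ contains $O(\Lambda)$ particles. Since $n\leq K+1$,
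\begin{equation}\label{mult}
\text{each particle belongs to }O(\Xi)\text{ tuples with }|z_\alpha|\leq\ell.
\end{equation}

\begin{lemma}\label{static}
In every configuration visited by the process,
\begin{gather}
\frac1N\sum_iw(s,x_i)\lesssim1,\qquad\frac1N\sum_{i\text{ crowded}}w(s,x_i)\lesssim L\,\Xi^{-4},\label{s1}\\
\frac1N\sum_\alpha Ww\lesssim L\,\Xi^{-3},\qquad\frac1N\sum_\alpha|U|w\lesssim\mathfrak m.\label{s2}
\end{gather}
Let $X$ be the sum of $w(\text{time},\text{site})/N$ over the particles which are crowded at their creation. Let $Y$ be the same sum over the reactions of order one whose reactant is crowded. Then
\begin{equation}\label{XY}
X\lesssim\Lambda\Theta^{-1}\cR+L\,\Xi^{-4},\qquad Y\lesssim L\,\Xi^{-4}.
\end{equation}
\end{lemma}
\begin{proof}
The bounds \eqref{s1} follow from Proposition \ref{local}(i)--(ii) and \eqref{w}, since $L\Lambda/(N\lambda^d)\lesssim L\Xi^{-4}$.

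If the first particle of $\alpha$ is not crowded, then $W\lesssim\Theta^{-1}$. By \eqref{mult}, the first sum in \eqref{s2} is therefore $O(\Xi\Theta^{-1}+L\Xi^{-3})$. For the second sum we use \eqref{U}. Each particle is the first member of $O(\Lambda^{n-1})$ contributing tuples, and $\Lambda^{n-1}=N^{n-1}\ell^{d_n}$.

When particle $i$ is created, there are $O(\Lambda)$ particles within $2\eta$ of the site. By \eqref{nu} and Remark \ref{order}, the conditional probability that $i$ is crowded is $O(\Lambda r_*/\eta)=O(\Lambda\Theta^{-1})$. Each reaction has $O(1)$ products, so the compensator of $X$ is $O(\Lambda\Theta^{-1}\cR)$. The compensator of $Y$ is $O(L\Xi^{-4})$ by \eqref{s1}. Both sums have jumps $O(\Xi^{-5})$, and we conclude by Lemma \ref{mart}(ii) with $\theta=\Xi^4$.
\end{proof}

\subsection{The balance identity}
A tuple is \emph{destroyed} when one of its members is removed. For a potential and a function $g$, define
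\[
\cE^g(\phi)=\frac1N\sum_{\alpha\text{ destroyed}}g(W)\,\phi,\qquad
\cA=\int\frac1N\sum_\alpha|\nabla W|^2w\,ds.
\]
In $\cE^g$, each term is evaluated at the time of destruction. We write $\cE$ for $\cE^g$ when $g(W)=W$.

\begin{lemma}\label{balance}
Let $g(W)=W$ or $g(W)=W-W^2/4$, and let $\phi$ be admissible. Then $\cA<\infty$ and
\[
\cE^g(\phi)=\int\frac1N\sum_\alpha\phi\,\cL[g(W)]\,ds+O\big(\Xi^{-2}(\cA+\cR+L^2)\big).
\]
\end{lemma}
\begin{proof}
We first justify It\^o's formula for each tuple. An overlap potential is smooth. For a reaction potential, a tuple in the closed zone is destroyed at that same instant. Before its destruction, it therefore stays in the open set where $W$ is smooth and $\cL W=U$. There $W(z_\alpha)-\int U(z_\alpha)\,ds$ is a bounded local martingale, so its bracket is finite. This gives $\cA<\infty$. By localization and the continuity of $W$, It\^o's formula holds up to and including the time of destruction.

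Let $\Omega_s=N^{-1}\sum_\alpha g(W)\phi$. Summing over the tuples and using \eqref{split}, we obtain
\[
\cE^g(\phi)=\Omega_{0-}-\Omega_{t^*}+\mathcal C+M
+\int\frac1N\sum_\alpha\Big(\phi\,\cL[g(W)]+g(W)(\partial_s+\bar D\Delta)\phi\Big)ds.
\]
Here $M$ is a continuous local martingale, and $\mathcal C$ is the sum of the jumps of $\Omega$ caused by the creation of particles.

Since $0\leq g(W)\leq W$, \eqref{s2} gives $|\Omega|\lesssim L\Xi^{-3}$. By \eqref{s2} and \eqref{w}, the term containing $(\partial_s+\bar D\Delta)\phi$ is $O(L^2\Xi^{-3})$.

A created particle enters $O(\Xi)$ contributing tuples. Unless it is crowded, all of them have $W\lesssim\Theta^{-1}$. By \eqref{XY},
\[
|\mathcal C|\lesssim\Xi\,(\Theta^{-1}\cR+X)\lesssim\Xi^{-3}(\cR+L).
\]

Finally, the Cauchy--Schwarz inequality, \eqref{mult}, \eqref{w} and \eqref{s2} yield
\begin{align*}
\langle M\rangle&\lesssim\frac1{N^2}\int\sum_i\Big|\sum_{\alpha\ni i}\nabla_{x_i}\big(g(W)\phi\big)\Big|^2ds\\
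&\lesssim\frac\Xi{N^2}\int\sum_\alpha\Big(|\nabla W|^2+\frac{W^2}{\varrho^2}\Big)w^2\,ds
\lesssim\Xi^{-4}(\cA+1).
\end{align*}
Lemma \ref{mart}(i) with $\theta=\Xi^2$ gives $|M|\lesssim\Xi^{-2}(\cA+L)$.
\end{proof}

\subsection{Elimination of overlapping reactions}
\begin{proposition}\label{elim}
We have $\cR\lesssim1$, and $\cA\lesssim1$ for every potential. Moreover,
\begin{equation}\label{over}
\frac1N\sum_{\text{overlapping reactions}}w(\text{time},\text{site})\lesssim L^2\Xi^{-2}.
\end{equation}
\end{proposition}
\begin{proof}
Take $g(W)=W-W^2/4$ and $\phi=w$. On $[0,1]$ we have $g(W)\geq3W/4$, $1/2\leq g'\leq1$ and $g''=-1/2$. Along the path of a tuple $\cL W\leq U$, so
\[
\cL[g(W)]=g'(W)\cL W-\frac12\sum_iD_{a_i}|\nabla_{x_i}W|^2\leq|U|-c|\nabla W|^2.
\]
We insert this in Lemma \ref{balance}, use \eqref{s2}, and absorb the term $\Xi^{-2}\cA$. The result is
\begin{equation}\label{upper}
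\cE(w)+\cA\lesssim\mathfrak m+\Xi^{-2}(\cR+L^2).
\end{equation}

A reaction of a complex $y$ with $|y|\geq2$ destroys a tuple on which the potential of $y$ equals $1$. Hence $\cR_y(w)\leq\cE(w)$ for that potential. If $|y|=1$, then $\cR_y(w)\lesssim1$ by \eqref{s1} and Lemma \ref{mart}(ii). Summing over $y$ gives $\cR\lesssim1+\Xi^{-2}\cR$. Thus $\cR\lesssim1$, and then $\cA\lesssim1$.

For an overlap potential, \eqref{strength} and \eqref{upper} now give $\cE(w)\lesssim L^2\Xi^{-2}$. By Lemmas \ref{comb} and \ref{thin}, each overlapping reaction destroys a tuple on which some overlap potential has $W\gtrsim1$. This tuple lies within $O(r_K)$ of the site. A tuple is destroyed only once, so \eqref{over} follows by summing over the overlap potentials.
\end{proof}

\subsection{Identification of the rates}
\begin{proposition}\label{rates}
For every $y\in\cY$ and every admissible $\phi$,
\[
\cR_y(\phi)=\kappa_y\int_0^{t^*}\!\!\int_{\T^d}\phi\,u^y\,dx\,ds+O\Big(\frac1G+h\sum_{j<j^*}e_j\Big).
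\]
\end{proposition}
\begin{proof}
Suppose first that $y$ consists of one particle, of species $a$. Then $\cR_y(\phi)$ has compensator $\kappa_y\int\langle\mu^a_s,\phi\rangle\,ds$, and the difference has bracket $O(\Xi^{-5})$. By Lemma \ref{mart}(i), the difference is $O(L\Xi^{-2})$. The claim follows from Proposition \ref{local}(i), since $\ell_0|\nabla\phi|\lesssim w/G$.

Let now $|y|=n\geq2$, and consider the reaction potential of $y$. Lemma \ref{balance} with $g(W)=W$ and Proposition \ref{elim} give
\begin{equation}\label{r1}
\cE(\phi)=\int\frac1N\sum_\alpha U\phi\,ds+O(L^2\Xi^{-2}).
\end{equation}
We treat the two sides separately.

$\bullet$ \textbf{The left-hand side.} In a reaction of $y$, the $y!$ tuples formed by the reactants have $W=1$, and their center is the site. These tuples contribute exactly $y!\,\cR_y(\phi)$.

Every other destroyed tuple meets the set of reactants without coinciding with it. There are $O(\Xi)$ contributing tuples of this kind per reaction. If the reaction has order at least two and is not overlapping, such a tuple is not tight. If it has order one and its reactant is not crowded, the tuple has diameter greater than $r_*$. In both cases $W\lesssim\Theta^{-1}$ by Lemma \ref{trunc}. The remaining reactions are controlled by \eqref{over} and \eqref{XY}. Hence
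\begin{equation}\label{r2}
|\cE(\phi)-y!\,\cR_y(\phi)|\lesssim\Xi\big(\Theta^{-1}\cR+L^2\Xi^{-2}+Y\big)\lesssim\frac1G.
\end{equation}

$\bullet$ \textbf{The right-hand side.} Fix $s\in I_j$, and let $H(x_1,\dots,x_n)=N^{n-1}U(z)\phi(s,\bar x)$. By \eqref{U},
\[
|H|+\ell|\nabla H|\lesssim\bar H:=\ell^{-d_n}w(s,x_1)\mathbf 1_{\{|z|\leq2\ell\}}.
\]
The integral of $\bar H$ against any product of the measures $\mu^a_s$ and $dx$ is $O(1)$.

Lists with a repeated particle contribute $O(\Lambda^{-1})$ to $\int H\,d\mu^{a_1}_s\cdots d\mu^{a_n}_s$. Up to this error, that integral equals $N^{-1}\sum_\alpha U\phi$.

We now replace the factors $\mu_s^{a_i}$ by $u_{a_i}(s)\,dx$, one at a time. On a cube of side $\ell_0$, the function $H$ oscillates by $O(\bar H\ell_0/\ell)=O(\bar H/G)$. By Proposition \ref{local}(i), each replacement therefore costs $O(e_{j-1}+G^{-1})$. Next we replace $u_{a_i}(s,x_i)$ by $u_{a_i}(s,\bar x)$, at a cost $O(\ell)$. Integrating in the variables $(\bar x,z)$ and using \eqref{U} and \eqref{strength}, we get
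\begin{equation}\label{r3}
\frac1N\sum_\alpha U\phi=y!\,\kappa_y\int_{\T^d}\phi\,u^y\,dx+O(e_{j-1}+G^{-1}).
\end{equation}
The claim follows from \eqref{r1}--\eqref{r3}.
\end{proof}

\section{Convergence proof}
\begin{proof}[Proof of Theorem \ref{main}]
Fix a species $a$, a time $t^*=t_{j^*}$ and a point $x_0$. We keep the conventions of Section \ref{sec:count}, and take $\phi(s,x)=p^a_{t^*-s+h}(x_0-x)$. Since $(\partial_s+D_a\Delta)\phi=0$, It\^o's formula gives
\begin{equation}\label{mild}
P^a_h\mu^a_{t^*}(x_0)=\langle\mu^a_{0-},\phi(0)\rangle+M
+\frac1N\sum_{\text{reactions}}\Big(\sum_{\text{products}}\phi(s,x_i)-\sum_{\text{reactants}}\phi(s,x_i)\Big),
\end{equation}
where the inner sums run over particles of species $a$.

The first term is a sum of independent variables of size $O(\Xi^{-5})$, with total variance $O(\Xi^{-5})$. The continuous martingale $M$ has bracket $O(L\Xi^{-5})$, by \eqref{w} and \eqref{s1}. By Lemma \ref{mart}(i) with $\theta=\Xi^2$, these two terms add up to $P^a_{t^*+h}u_a(0)(x_0)+O(1/G)$.

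In the last term, reactants and products lie within $O(N^{-1/d})$ of the site. Evaluating $\phi$ at the site therefore costs $O(\cR N^{-1/d}/\lambda)=O(1/G)$. What remains is
\[
\frac1N\sum_{\text{reactions }y\to y'}(y'_a-y_a)\,\phi(\text{time},\text{site}).
\]
Replacing each $y'_a$ by its mean $\sum_{y'}p(y,y')y'_a$ changes this sum by a martingale indexed by the reactions. Its jumps are $O(\Xi^{-5})$ and its bracket is $O(\Xi^{-5}\cR)$, so it is $O(1/G)$ as well.

We now apply Proposition \ref{rates} and Duhamel's formula for \eqref{RD}:
\begin{align*}
P^a_h\mu^a_{t^*}(x_0)
&=P^a_h\Big[P^a_{t^*}u_a(0)+\int_0^{t^*}P^a_{t^*-s}F_a(u(s))\,ds\Big](x_0)+O\Big(\frac1G+h\sum_{j<j^*}e_j\Big)\\
&=u_a(t^*,x_0)+O\Big(\frac1G+h\sum_{j<j^*}e_j\Big).
\end{align*}
W.o.p.\ this holds simultaneously for all $a$, all $j^*$ with $t_{j^*}\leq\tau$, and all $x_0$ in a grid of mesh $N^{-3}$. The left-hand side is Lipschitz in $x_0$, with constant $O(\lambda^{-d-1})=O(N^2)$. So the estimate extends to every $x_0$, and w.o.p.
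\[
e_{j^*}\lesssim\frac1G+h\sum_{j<j^*}e_j\qquad\text{whenever }t_{j^*}\leq\tau.
\]
The discrete Gr\"onwall inequality gives $e_j\lesssim1/G$ for all $t_j\leq\tau$.

Consequently the process is not halted by rule (b) of Definition \ref{halt}. By Proposition \ref{local}, it is not halted by rule (a) either. Hence w.o.p.\ $\tau=t_J>T$, and there is no explosion in $[0,T]$. Part (i) of the theorem is now Proposition \ref{local}(i).

For part (ii), take $t^*=t_J$ and any $x_0$. On $[0,T]$ we have $\varrho^2\geq T'-T$, so $w\approx1$ there. Thus $\psi$, extended by zero, is admissible, and Proposition \ref{rates} gives the claim.
\end{proof}

\section{Appendix}
We record the martingale inequality used above, in a standard form going back to Freedman \cite{Fr}. Time may be discrete or continuous, and $\langle M\rangle$ denotes the predictable bracket. Unless stated otherwise it is applied with $x=L$, so that its conclusion holds w.o.p.

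\begin{lemma}\label{mart}
Let $\theta,x>0$. Each of the following holds at all times simultaneously, with probability at least $1-2e^{-x}$.
\begin{enumerate}[(i)]
\item If $M$ is a local martingale with $M_0=0$ and jumps bounded by $1/\theta$, then $|M|\leq\theta\langle M\rangle+x/\theta$.
\item If $X$ is an adapted sum of jumps in $[0,1/\theta]$, with compensator $\widehat X$, then $X\leq2\widehat X+x/\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $e^r\leq1+r+r^2$ for $|r|\leq1$, the processes $\exp(\pm\theta M-\theta^2\langle M\rangle)$ are positive supermartingales. The maximal inequality gives (i). For (ii), apply (i) to $M=X-\widehat X$, whose bracket is at most $\widehat X/\theta$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AP} I. Ampatzoglou, N. Pavlovi\'c, \emph{Rigorous derivation of a binary-ternary Boltzmann equation for a dense gas of hard spheres}, arXiv preprint (2020).
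\bibitem{APW} I. Ampatzoglou, N. Pavlovi\'c, W. Warner, \emph{Derivation of the higher order Boltzmann equation for hard spheres}, arXiv preprint.
\bibitem{AB} S. S. Andrews, D. Bray, \emph{Stochastic simulation of chemical reactions with spatial resolution and single molecule detail}, Phys. Biol. 1 (2004), 137--151.
\bibitem{AT} L. Arnold, M. Theodosopulu, \emph{Deterministic limit of the stochastic model of chemical reactions with diffusion}, Adv. Appl. Probab. 12 (1980), 367--379.
\bibitem{DFL} A. De Masi, P. A. Ferrari, J. L. Lebowitz, \emph{Reaction-diffusion equations for interacting particle systems}, J. Stat. Phys. 44 (1986), 589--644.
\bibitem{DP} A. De Masi, E. Presutti, \emph{Mathematical Methods for Hydrodynamic Limits}, Lecture Notes in Math. 1501, Springer, 1991.
\bibitem{Fl} M. B. Flegg, \emph{Smoluchowski reaction kinetics for reactions of any order}, SIAM J. Appl. Math. 76 (2016), 1403--1432.
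\bibitem{Fr} D. A. Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. 3 (1975), 100--118.
\bibitem{HR} A. Hammond, F. Rezakhanlou, \emph{The kinetic limit of a system of coagulating Brownian particles}, Arch. Ration. Mech. Anal. 185 (2007), 1--67.
\bibitem{HT} V. H\'ars, J. T\'oth, \emph{On the inverse problem of reaction kinetics}, Colloq. Math. Soc. J\'anos Bolyai 30 (1981), 363--379.
\bibitem{IMS} S. A. Isaacson, J. Ma, K. Spiliopoulos, \emph{Mean field limits of particle-based stochastic reaction-diffusion models}, SIAM J. Math. Anal. 54 (2022), 453--511.
\bibitem{LN} R. Lang, X. X. Nguyen, \emph{Smoluchowski's theory of coagulation in colloids holds rigorously in the Boltzmann-Grad-limit}, Z. Wahrsch. Verw. Gebiete 54 (1980), 227--280.
\bibitem{LLN} T. S. Lim, Y. Lu, J. Nolen, \emph{Quantitative propagation of chaos in a bimolecular chemical reaction-diffusion model}, SIAM J. Math. Anal. 52 (2020), 2098--2133.
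\bibitem{NRT} P. T. Nam, J. Ricaud, A. Triay, \emph{Dilute Bose gas with three-body interaction: recent results and open questions}, arXiv:2202.13967.
\bibitem{Oe} K. Oelschl\"ager, \emph{On the derivation of reaction-diffusion equations as limit dynamics of systems of moderately interacting stochastic processes}, Probab. Theory Related Fields 82 (1989), 565--586.
\bibitem{PS} S. C. Port, C. J. Stone, \emph{Brownian Motion and Classical Potential Theory}, Academic Press, 1978.
\bibitem{Sm} M. von Smoluchowski, \emph{Versuch einer mathematischen Theorie der Koagulationskinetik kolloider L\"osungen}, Z. Phys. Chem. 92 (1917), 129--168.
\bibitem{Sz} A.-S. Sznitman, \emph{Propagation of chaos for a system of annihilating Brownian spheres}, Comm. Pure Appl. Math. 40 (1987), 663--690.
\bibitem{Vi} F. L. A. Visconti, \emph{Ground state energy of dilute Bose gases with two-body and three-body interactions}, arXiv:2402.05646.
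\end{thebibliography}
\end{document}
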